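# Erdős's conjecture on trigonometric sums with frequencies ⌊exp(k^α)⌋

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\sum_{k\le N}\cos(2\pi\lfloor e^{k^\alpha}\rfloor x)$ satisfies the central limit theorem for every $\alpha>0$, as Erdős conjectured. It also satisfies the law of the iterated logarithm. The central limit theorem, with convergence of all moments, extends to all sufficiently regular frequencies of superpolynomial growth. The proof combines the correlation graphs of Prochno and Strzelecka with the determinant method.

## 1. Introduction

For positive integers $n_k$, consider
$$S_N(x)=\sum_{k\le N}\cos(2\pi n_kx)$$
as a random variable on $[0,1]$ with Lebesgue measure.

### Previous results

Salem and Zygmund [SZ] proved the central limit theorem (CLT) $S_N/\sqrt{N/2}\Rightarrow\mathcal N(0,1)$ when $n_{k+1}/n_k\ge q>1$. In 1962 Erdős [E] weakened the hypothesis to $n_{k+1}/n_k\ge1+c_k/\sqrt k$ with $c_k\to\infty$. This gap condition is optimal.

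Erdős's theorem covers $n_k=\lfloor e^{k^\alpha}\rfloor$ for $\alpha>1/2$, and he conjectured that the CLT holds for this sequence for every $\alpha>0$. Murai [M] proved it for $\alpha>4/9$, and I know of no later improvement. Kaufman [K] treated $\lfloor e^{ck^\alpha}\rfloor$ for almost every $c$. Takahashi's law of the iterated logarithm [T] covers $\alpha>1/2$.

Below Erdős's gap condition, limit theorems are also known under Diophantine hypotheses [B], for Hardy–Littlewood–Pólya sequences, and for random sequences; see the survey [ABT2]. In particular, [ABT1] treats random sequences of barely superpolynomial growth.

### New results

**Theorem 1.** For every $\alpha>0$, the sequence $n_k=\lfloor e^{k^\alpha}\rfloor$ satisfies
$$\frac{S_N}{\sqrt{N/2}}\Rightarrow\mathcal N(0,1),\qquad \limsup_{N\to\infty}\frac{S_N}{\sqrt{N\log\log N}}=1\quad\text{a.e.}$$

Call a sequence $(n_k)$ of positive integers **admissible** if there is $g\in C^\infty[x_0,\infty)$ with $g'>0$ such that:

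- **(A1)** $g^{(j)}(x)/g'(x)^j\to0$ as $x\to\infty$, for every $j\ge2$;
- **(A2)** $n_k=e^{g(k)}\bigl(1+O_A(k^{-A})\bigr)$ for every $A>0$.

Examples are $\lfloor e^{k^\alpha}\rfloor$ for $\alpha>0$, $\lfloor e^{(\log k)^\beta}\rfloor$ for $\beta>1$, $\lfloor k^{\log\log k}\rfloor$ for $k\ge3$, and the partition numbers $p(k)$; see Section 7.

**Theorem 2.** Let $(n_k)$ be admissible.

(a) Let $\mu_m$ be the $m$-th moment of $\mathcal N(0,1)$. For all $m\ge1$ and $\sigma>0$,
$$\mathbb E\bigl(S_N/\sqrt{N/2}\bigr)^m=\mu_m+O(N^{-1/2+\sigma}).$$

(b) The process $(S_{\lfloor Nt\rfloor}/\sqrt{N/2})_{0\le t\le1}$ converges in law to Brownian motion.

(c) If $xg'(x)\ge(\log x)^\delta$ for some $\delta>0$ and all large $x$, then $\limsup S_N/\sqrt{N\log\log N}=1$ a.e.

Theorem 1 is the case $g(x)=x^\alpha$. For convergence of moments, the range of growth rates is sharp.

**Corollary 3.** Let $g\ge0$ be a smooth function in a Hardy field, for example a logarithmico-exponential function, and let $n_k=\lfloor e^{g(k)}\rfloor$. All moments of $S_N/\sqrt{N/2}$ converge to the Gaussian moments if and only if $g(x)/\log x\to\infty$.

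These results follow from an arithmetic theorem. Given signs $\varepsilon_1,\dots,\varepsilon_m\in\{\pm1\}$, call $(k_1,\dots,k_m)$ **paired** if the positions can be partitioned into pairs $\{i,j\}$ with $k_i=k_j$ and $\varepsilon_i=-\varepsilon_j$.

**Theorem 4.** Let $(n_k)$ be admissible, $m\ge1$ and $\sigma>0$. Uniformly in the signs and in $\nu\in\mathbb Z$, the equation
$$\varepsilon_1n_{k_1}+\dots+\varepsilon_mn_{k_m}=\nu,\qquad 1\le k_i\le N,$$
has $O(N^{(m-1)/2+\sigma})$ unpaired solutions.

### Method

Prochno and Strzelecka [PS] study lacunary sequences with integer ratios. They replace a dependency graph by a *correlation graph*, whose edges depend on the order $m$ of the moment. Indices are joined when they are close, with a threshold chosen so that every $m$-term relation splits along connected components.

We use such a graph, joining frequencies whose ratio is at most $N^{\Lambda+1}$, where $\Lambda$ depends on $m$. There are two new difficulties. Without divisibility, relations split only approximately. Also, the degree of the graph is too large for a count of all connected tuples to suffice.

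We therefore count connected *approximate relations* by the determinant method of Bombieri–Pila [BP] and Pila–Wilkie [PW]. Habegger [Hab] showed that this method tolerates polynomially small errors, and Lemma 6 is a simple form of that principle. The main new step is Proposition 7. Related counts of exact relations are due to Salberger and Wooley [SW] for high integer powers and to Harrison [Har] for irrational powers.

## 2. Preliminaries

### The function $g$

Put $F=e^g$ and $L=1/g'$. By (A1), $L'\to0$. Hence $L(x)=o(x)$, that is, $xg'(x)\to\infty$. Together with (A2), this gives
$$n_{k+1}\ge(1+1/k)\,n_k\quad\text{for large }k.\tag{1}$$
Condition (A1) also gives
$$F^{(j)}=(1+o(1))(g')^jF\quad(j\ge1),\qquad(\log L)'=o(g').\tag{2}$$

Since $L'\to0$, we have $L(a+L(a)u)\sim L(a)$ as $a\to\infty$, uniformly for $|u|\le1$. By (A1) it follows that
$$g(a+L(a)u)-g(a)\to u,\qquad \frac{F(a+L(a)u)}{F(a)}\to e^u\tag{3}$$
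in $C^r[-1,1]$, for every $r$.

### Geometric tools

The *complexity* of a semialgebraic set is a bound for the ambient dimension and for the number and degrees of the polynomials describing it. The coefficients are arbitrary real numbers. The complexity of a function is that of its graph.

We use the following standard facts [BCR]. All bounds in them depend only on complexity.

- Boolean operations, projections, boundaries and derivatives preserve bounded complexity.
- A semialgebraic function is $C^1$ on an open subset of its domain that has bounded complexity and full measure in the domain.
- A semialgebraic subset of $\mathbb R$ has boundedly many components.
- A semialgebraic function $w$ of one variable is piecewise monotone with boundedly many pieces. It satisfies $Q(t,w(t))=0$ for a nonzero polynomial $Q$ of bounded degree.

We also use two published theorems.

**(YG)** (Yomdin–Gromov; see [G], [PW].) Let $r\ge1$. A semialgebraic subset of $[0,1]^d$ of dimension less than $d$ and complexity at most $K$ is covered by the images of $O_{K,r}(1)$ maps $(0,1)^{d-1}\to\mathbb R^d$ of class $C^r$, whose partial derivatives of order at most $r$ are bounded by $1$.

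**(P)** Let $W\subset\mathbb C^h$ be an irreducible variety of dimension $d$ and degree $e$. A cube of side $M\ge1$ contains $O_{h,e}(M^d)$ integer points of $W$. If $d\ge1$ and $e\ge2$, it contains $O_{h,e,\sigma}(M^{d-1/2+\sigma})$ of them, for every $\sigma>0$.

The first bound in (P) is elementary. The second is due to Pila [P, Theorem A]. (If $W$ is not defined over $\mathbb Q$, it also follows by intersecting $W$ with a distinct conjugate.)

**Lemma 5.** Let $E\subset[0,1]^d$ have volume $v>0$. Let $H$ be $C^1$ near $E$, with $|H|\le\delta$ on $E$. Suppose that $E$ and $H$ are semialgebraic of complexity at most $K$. Then $|\nabla H|\ll_K\delta/v$ on a semialgebraic subset of $E$ of complexity $O_K(1)$ and volume at least $v/2$.

*Proof.* Each axis-parallel line meets $E$ in $O_K(1)$ points and intervals on which $H$ is monotone. Hence $\int_E|\partial_iH|\ll_K\delta$ for each $i$. Apply Chebyshev's inequality. ∎

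**Lemma 6.** Given $h\ge1$ and $0<\sigma<1$, there are positive integers $B,\lambda$, depending only on $h,\sigma$, with the following property. Let $1\le d\le h$, let $K$ be fixed, and let $N$ be large in terms of $h,\sigma,K$. Let $0<L_1,\dots,L_d\le N$. Suppose that $E\subset[0,1]^d$ is semialgebraic, of complexity at most $K$ and volume at most $N^{-\lambda}$.

Then $E\cap\prod_iL_i^{-1}\mathbb Z$ is covered by the zero sets of $O_{h,\sigma,K}(N^\sigma)$ nonzero real polynomials of degree at most $B$.

*Proof.* Put $D=\binom{B+d}{d}$ and $r=\lceil3Bd/\sigma\rceil$. Choose $B$ so large that $r^{d-1}\le D/2$ for every $d\le h$. Put $\lambda=3Bh$ and $\rho=N^{-3B}$.

The set $E$ contains no cube of side $2\rho$. So each of its points is within $\rho$ of $\partial E$ in the maximum norm. Apply (YG) to $\partial E$, and divide each parameter domain into cubes of side at most $N^{-\sigma/d}$. This covers $\partial E$ by $O(N^\sigma)$ patches.

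Take $D$ points of $E\cap\prod_iL_i^{-1}\mathbb Z$ within $\rho$ of one patch, near its points with parameters $t_1,\dots,t_D$. Form the $D\times D$ matrix of the values at these lattice points of all monomials $u^\gamma$ with $|\gamma|\le B$. By Taylor's theorem its entries are
$$T_\gamma(t_s)+O(N^{-3B}),$$
where $T_\gamma$ is a polynomial of degree less than $r$ in $d-1$ variables.

The matrix $(T_\gamma(t_s))$ has bounded entries and rank at most $r^{d-1}\le D/2$. By multilinearity, our determinant is $O(N^{-3BD/2})$. On the other hand, multiplying column $\gamma$ by $\prod_iL_i^{\gamma_i}\le N^B$ makes the matrix integral. A nonzero determinant would therefore have modulus at least $N^{-BD}$.

So all such determinants vanish, and one nonzero polynomial of degree at most $B$ vanishes at all our lattice points near the patch. ∎

## 3. Approximate relations in a small box

Fix $0<\sigma<1$ and put $\eta=N^{-\sigma}$. A **window** is a nonempty set of the form
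$$\{k\in\mathbb Z\cap[N^\sigma,N]:\ t\eta\le g(k)<(t+1)\eta\},\qquad t\in\mathbb Z.$$
The windows partition $\mathbb Z\cap[N^\sigma,N]$ into sets of consecutive integers.

**Proposition 7.** Let $h\ge1$, and let $\Lambda$ be sufficiently large in terms of $h$ and $\sigma$ only. Fix $A>0$. Let $J_1,\dots,J_h$ be windows whose least elements $a_i$ satisfy $|g(a_i)-g(a_j)|\le A\log N$. Put $M=\max|J_i|$ and $F_0=\min F(a_i)$.

For large $N$, any signs and any $c\in\mathbb R$, the number of unpaired $k\in J_1\times\dots\times J_h$ with
$$\Bigl|\sum_i\varepsilon_iF(k_i)-c\Bigr|\le3N^{-\Lambda}F_0\tag{4}$$
is $O\bigl(N^{(2^h+1)\sigma}M^{(h-1)/2}\bigr)$.

Implied constants and the threshold for $N$ may depend on $g,h,\sigma,\Lambda,A$. They do not depend on $c$ or on the windows. It will be essential that $\Lambda$ does not depend on $A$.

*Proof.* Take $B,\lambda$ from Lemma 6. Call a semialgebraic set or function **tame** if its complexity is bounded in terms of $h,\sigma$ alone.

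**Step 1: a semialgebraic model.** Put
$$L_i=L(a_i),\quad u_i=\frac{k_i-a_i}{L_i},\quad \varphi_i(u)=\frac{F(a_i+L_iu)}{F(a_i)},\quad b_i=\frac{\varepsilon_iF(a_i)}{F_0}.$$
Then $1\le|b_i|\le N^A$ and $L_i\le N$. By (2), $N^{-1}\le L_i/L_j\le N$ for large $N$. By (3), $k_i\in J_i$ implies $0\le u_i\le2\eta$.

Choose an integer $R$ with $\sigma(R-2)\ge A+\Lambda+1$; in particular $R>\Lambda$. Let $p_i$ be the Taylor polynomial of $\varphi_i$ at $0$ of degree $R$. By (3), on $[0,2\eta]$ we have
$$|b_i|\,|\varphi_i^{(r)}-p_i^{(r)}|\le N^{-\Lambda}\quad(0\le r\le3),\tag{5}$$
$$\varphi_i^{(r)}=1+o(1),\qquad p_i^{(r)}=1+o(1)\quad(0\le r\le R).\tag{6}$$

Define
$$P(u)=\sum_ib_ip_i(u_i)-c/F_0,\qquad X=\{u\in[0,2\eta]^h:\ |P(u)|\le(h+3)N^{-\Lambda}\}.$$
Let $Z$ be the set of solutions of (4) in $J_1\times\dots\times J_h$, written in the coordinates $u$. Then $Z\subset X\cap\prod_iL_i^{-1}\mathbb Z$. The complexity of $X$ is $O(1)$, although $X$ need not be tame.

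A **$d$-set** is the common zero set in $\mathbb C^h$ of nonzero real polynomials $Q_I\bigl((u_i)_{i\in I}\bigr)$ of degree at most $B$, one for each $I\subset\{1,\dots,h\}$ with $|I|=d+1$. The only $h$-set is $\mathbb C^h$. A $d$-set has dimension at most $d$. By Bézout's inequality, the number and degrees of its irreducible components are bounded. Write $\pi_I$ for the projection to the coordinates in $I$.

**Step 2: if $V$ is a $d$-set with $d>h/2$, then $\operatorname{vol}\pi_I(X\cap V)\le N^{-\lambda}$ whenever $|I|=d$.**

Suppose that this fails, say for $I=\{1,\dots,d\}$. Write $u=(x,y)$ with $x\in\mathbb R^d$. For $x$ outside a null set and $(x,y)\in X\cap V$, each $y_j$ is one of the at most $B$ real roots of the nonzero polynomial $Q_{I\cup\{j\}}(x,\cdot)$. Numbering these roots in increasing order gives at most $B^{h-d}$ tame maps $x\mapsto y(x)$. After discarding null sets, each map is $C^1$ on a tame open set.

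Since $d>h-d$, the derivative $Dy(x)$ has a nonzero kernel. Let $v(x)$ be the lexicographically largest vector in this kernel with maximum norm $1$. The map $v$ is tame. (If $d=h$, the kernel is all of $\mathbb R^d$.)

By the pigeonhole principle, for one of the maps $y$ and after relabelling the coordinates of $x$, the set
$$E=\{x:\ (x,y(x))\in X,\ |v_1(x)|=1\}$$
has volume $\gg N^{-\lambda}$. Apply Lemma 5 to $H(x)=P(x,y(x))$. Because $Dy(x)v(x)=0$, we obtain
$$\Bigl|\sum_{i\le d}v_i(x)b_ip_i'(x_i)\Bigr|=|\nabla H(x)\cdot v(x)|\ll N^{\lambda-\Lambda}\tag{7}$$
on a subset of $E$ of volume $\gg N^{-\lambda}$ and complexity $O(1)$. By Fubini's theorem and the bound on components, this subset contains a segment of length $\gg N^{-\lambda}$ parallel to the first axis.

On this segment write $t=x_1$. The numbers $b_ip_i'(x_i)/b_1$ with $i\ge2$ are constant there. Complexity does not depend on coefficients, so
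$$w(t)=-\sum_{i=2}^d\frac{v_i(x)}{v_1(x)}\cdot\frac{b_ip_i'(x_i)}{b_1}$$
is a tame function of $t$. Hence $Q(t,w(t))=0$ for a nonzero polynomial $Q$ of degree at most $B'=B'(h,\sigma)$. Normalize $Q$ so that its largest coefficient has modulus $1$. Put $D'=(B'+1)^2$, and require $\Lambda>D'\lambda$.

By (7) and $|b_1|\ge1$, we have $|p_1'-w|\ll N^{\lambda-\Lambda}$ on the segment. In particular, both $p_1'$ and $w$ are bounded there. Thus the polynomial $q(t)=Q(t,p_1'(t))$, which has degree $O(1)$, is $O(N^{\lambda-\Lambda})$ on the segment. Markov's inequality for derivatives of polynomials gives, on the segment,
$$q^{(r)}(t)\ll N^{(r+1)\lambda-\Lambda}=o(1)\qquad(0\le r<D').$$
By (6) and $t=o(1)$, the derivatives of $Q(t,e^t)$ at $0$ of orders less than $D'$ are all $o(1)$.

However, the linear map sending $Q$ to these derivatives is injective. Indeed, $Q(t,e^t)$ is annihilated by the operator $\prod_{s=0}^{B'}(d/dt-s)^{B'+1}$ of order $D'$, and it vanishes identically only if $Q=0$. An injective linear map on a fixed finite-dimensional space is bounded below on normalized vectors. This is a contradiction for large $N$.

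**Step 3: descent.** Let $V$ be a $d$-set with $d>h/2$. By Step 2, Lemma 6 applies to each of the $\binom hd$ projections $\pi_I(X\cap V)$. Choosing one of the resulting polynomials for each $I$ defines a $(d-1)$-set. So $Z\cap V$ is covered by $O(N^{\binom hd\sigma})$ sets of this kind.

Start with $V=\mathbb C^h$ and iterate down to $d=\lfloor h/2\rfloor$. This covers $Z$ by $O(N^{2^h\sigma})$ $d$-sets. If $h$ is odd, (P) finishes the proof.

Now let $h=2d$, and let $W$ be an irreducible component of one of these $d$-sets. We apply (P) in the coordinates $k$. It gives $|Z\cap W|\ll M^{d-1/2}N^\sigma$ if $\dim W<d$, if $\deg W\ge2$, or if $Z\cap W$ lies in an affine subspace of dimension less than $d$. These contributions are acceptable.

In the remaining case, $W$ is an affine $d$-plane spanned by points of $Z$. If all projections $\pi_I(X\cap W)$ with $|I|=d$ have volume at most $N^{-\lambda}$, we descend once more. Since $\sum_j\binom hj=2^h$, such planes contribute $O(N^{2^h\sigma}M^{d-1})$ in total. The other planes contribute no unpaired tuples, by the next step.

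**Step 4: if such a plane $W$ has $\operatorname{vol}\pi_I(X\cap W)>N^{-\lambda}$ for some $|I|=d$, then all tuples in $Z\cap W$ are paired.**

Take $I=\{1,\dots,d\}$. In the original coordinates, $W$ is a graph
$$k_j=\sum_{i\le d}\mu_{ji}k_i+\nu_j\qquad(j>d).$$
By Cramer's rule, the coefficients are rationals with numerators and a common denominator of size $O(N^h)$. In the coordinates $u=(x,y)$, the graph is $y=Tx+y^0$, where $T_{ji}=\mu_{ji}L_i/L_j$.

In this step $C$ denotes constants depending only on $h,\sigma$. The nonzero entries of $T$ have modulus between $N^{-C}$ and $N^C$. If $T$ is invertible, the entries of $T^{-1}$ have modulus at most $N^C$. Call a quantity *negligible* if it is $O(N^{C-\Lambda})$. Only boundedly many constants $C$ occur, and we take $\Lambda$ large compared with all of them.

Apply Lemma 5 successively to $H(x)=P(x,Tx+y^0)$ and to its first and second partial derivatives. We find a point $(x,y)\in X\cap W$ at which all derivatives of $H$ of orders $1,2,3$ are $O(N^{3\lambda-\Lambda})$. By (5), the derivatives of these orders of
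$$G(x)=\sum_{i\le d}b_i\varphi_i(x_i)+\sum_{j>d}b_j\varphi_j\bigl((Tx+y^0)_j\bigr)$$
are negligible at this point.

*The matrix $T$ is invertible.* Otherwise take $v\in\ker T$ with $\|v\|_\infty=|v_i|=1$. Then $\partial_i\partial_vG=v_ib_i\varphi_i''(x_i)$ has modulus at least $1/2$, so it is not negligible.

*Each row and column of $T$ has exactly one nonzero entry.* Fix a row $j$, and choose $v$ so that $Tv$ is the $j$-th coordinate vector. For $i\ne l$, the quantity
$$\partial_v\partial_i\partial_lG=b_jT_{ji}T_{jl}\varphi_j'''(y_j)$$
is negligible. This forces $T_{ji}T_{jl}=0$. The assertion now follows from invertibility.

Thus the coordinates are matched in pairs $(i,j)$, with $k_j=\mu k_i+\nu$ on $W$. Fix one pair, and put $s=a_i+L_ix_i$ and $t=a_j+L_jy_j=\mu s+\nu$. Both numbers lie in $[N^\sigma,2N]$. We have
$$\partial_i^rG=\frac{L_i^r}{F_0}\Bigl(\varepsilon_iF^{(r)}(s)+\varepsilon_j\mu^rF^{(r)}(t)\Bigr)\qquad(r=1,2).$$
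The first term equals $b_i\varphi_i^{(r)}(x_i)$ and has modulus at least $1/2$. Dividing by it shows that
$$1+\varepsilon_i\varepsilon_j\mu^r\frac{F^{(r)}(t)}{F^{(r)}(s)}\quad\text{is negligible for }r=1,2.\tag{8}$$

Since $F''>0$, the case $r=2$ gives $\varepsilon_j=-\varepsilon_i$. Eliminating $\mu$ from (8) shows that $\Psi(t)-\Psi(s)$ is negligible, where $\Psi=\log\bigl((F')^2/F''\bigr)$. By (2), both $\Psi'$ and $(\log F')'$ equal $(1+o(1))g'$. Also $g'\ge1/N$ on $[N^\sigma,2N]$. Hence $t-s$ and $\log F'(t)-\log F'(s)$ are negligible.

By (8), $\mu-1$ is negligible. So is $\nu=(t-s)-(\mu-1)s$. These are rationals with denominators $O(N^h)$, so $\mu=1$ and $\nu=0$. Thus $k_j=k_i$ on $W$, which completes Step 4 and the proof. ∎

## 4. The correlation graph and the proof of Theorem 4

Fix $m$ and $0<\sigma<1$. Choose $\Lambda\ge2$ so that Proposition 7 holds for all $h\le m$. In this section, $C$ denotes constants depending only on $m$.

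Define the **correlation graph** on $\mathbb Z\cap[N^\sigma,N]$ by
$$k\sim l\iff|g(k)-g(l)|\le(\Lambda+1)\log N.$$
A tuple is *connected* if its entries induce a connected subgraph.

**Lemma 8.** Let $h\le m$. Uniformly in the signs and in $c\in\mathbb R$, the number of connected unpaired $h$-tuples with
$$\Bigl|\sum_i\varepsilon_iF(k_i)-c\Bigr|\le N^{-\Lambda}\min_iF(k_i)\tag{9}$$
is $O(N^{(h-1)/2+C\sigma})$.

*Proof.* In a connected tuple, the values $g(k_i)$ differ by at most $m(\Lambda+1)\log N$. So the windows containing its entries satisfy the hypothesis of Proposition 7 with $A=m(\Lambda+1)+1$. Moreover, (9) implies (4), because $e^\eta\le3$.

Suppose that $h\ge3$. Given the window $J$ of largest cardinality, there are $O((N^\sigma\log N)^{h-1})$ choices for the other windows. The total count is therefore
$$\ll N^{C\sigma}\sum_J|J|^{(h-1)/2}\le N^{C\sigma}\Bigl(\sum_J|J|\Bigr)^{(h-1)/2}\le N^{(h-1)/2+C\sigma}.$$

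Suppose that $h\le2$. Since $g'\ge1/N$ on $[N^\sigma,N]$, an unpaired tuple satisfies $|\sum_i\varepsilon_iF(k_i)|\ge N^{-1}\min_iF(k_i)$. Then (9) gives
$$(2N)^{-1}\min_iF(k_i)\le|c|\le3\max_iF(k_i).$$
So every $g(k_i)$ is within $O(\log N)$ of $\log|c|$. There are $O((N^\sigma\log N)^h)$ choices of windows in all, and Proposition 7 with $M\le N$ gives the bound. ∎

*Proof of Theorem 4.* First restrict all indices to $[N^\sigma,N]$. We show by induction on $r\le m$ that every equation $\sum_{i\le r}\varepsilon_in_{k_i}=\nu$ has $O(N^{(r-1)/2+C\sigma})$ unpaired solutions. There are $O(N^{r/2})$ paired tuples, so the equation then has $O(N^{r/2+C\sigma})$ solutions in all.

Given a solution, consider the subgraph induced by its entries. Let $I$ be the set of positions whose entries lie in the component of the largest entry. Put $h=|I|$ and $F_*=\min_{i\in I}F(k_i)$.

An entry lying between two entries of this component also belongs to it. Hence
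$$n_{k_i}\le2F(k_i)\le2N^{-\Lambda-1}F_*\qquad(i\notin I).$$
For $i\in I$ we have $F(k_i)\le N^{m(\Lambda+1)}F_*$ and $k_i\ge N^\sigma$. Condition (A2), with a large enough exponent, gives
$$|n_{k_i}-F(k_i)|\ll N^{-\Lambda-1}F_*\qquad(i\in I).$$
Thus, for large $N$, the connected tuple $(k_i)_{i\in I}$ satisfies (9) with $c=\nu$.

Fix $I$. Once $(k_i)_{i\in I}$ is chosen, the other entries solve an equation of the same form in $r-h$ variables. An unpaired solution falls into one of two cases.

- *The tuple on $I$ is unpaired.* By Lemma 8 it has $O(N^{(h-1)/2+C\sigma})$ choices. By induction the rest has $O(N^{(r-h)/2+C\sigma})$ choices, or one choice if $h=r$.
- *The tuple on $I$ is paired.* It has $O(N^{h/2})$ choices. The rest is nonempty and unpaired, so it has $O(N^{(r-h-1)/2+C\sigma})$ choices.

Both cases give the required bound.

Finally, consider solutions with at least one index below $N^\sigma$. Those indices have $O(N^{m\sigma})$ choices. At most $m-1$ variables remain, and by the above they have $O(N^{(m-1)/2+C\sigma})$ choices. Since $\sigma$ is arbitrary and $C$ depends only on $m$, the theorem follows. ∎

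## 5. Proof of Theorem 2(a) and (b)

Let $c_1,\dots,c_N\in[-1,1]$, and let $U_1,U_2,\dots$ be independent and uniform on $[0,1]$. Put
$$S=\sum_{k\le N}c_k\cos(2\pi n_kx),\qquad S'=\sum_{k\le N}c_k\cos(2\pi U_k).$$
Expand the cosines into exponentials. Then $\mathbb ES^m$ is the sum of $2^{-m}c_{k_1}\cdots c_{k_m}$ over all signs and all solutions of $\sum_i\varepsilon_in_{k_i}=0$. The same sum over the paired tuples equals $\mathbb E(S')^m$. By Theorem 4, uniformly in the weights,
$$\mathbb ES^m=\mathbb E(S')^m+O(N^{(m-1)/2+\sigma}).\tag{10}$$

The odd cumulants of $S'$ vanish, and each even cumulant is $O(\sum c_k^2)$. Therefore
$$\mathbb E(S')^m=\mu_m\Bigl(\tfrac12\sum c_k^2\Bigr)^{m/2}+O(N^{m/2-1}).$$
Taking $c_k=1$ proves (a). Taking piecewise constant weights, the method of moments and the Cramér–Wold device give convergence of the finite-dimensional distributions in (b).

For (b) and (c) we may assume, by (1), that $(n_k)$ is strictly increasing. Changing finitely many terms alters $S_N$ by $O(1)$. The Carleson–Hunt theorem [Hu] then gives, for $1<p<\infty$,
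$$\Bigl\|\max_{a\le n\le b}|S_n-S_a|\Bigr\|_p\ll_p\|S_b-S_a\|_p.\tag{11}$$

Split $[0,N]$ into $O(1/\tau)$ intervals of length at most $\tau N$. By (10) and (11) with $m=p=4$, the probability that $S_n$ oscillates by more than $\xi\sqrt N$ on one of them is $O(\tau\xi^{-4})+o(1)$ as $N\to\infty$. Letting $\tau\to0$ gives tightness, and (b) follows. ∎

## 6. Proof of Theorem 2(c)

We use the martingale blocking method of Berkes and of Philipp and Stout; see [B], [PhS]. We need the following theorem of Stout [St].

*Let $(Y_j,\mathcal F_j)$ be martingale differences with $s_j^2=\sum_{i\le j}\mathbb E(Y_i^2\mid\mathcal F_{i-1})\to\infty$ a.s. Suppose that $|Y_j|\le K_js_j(\log\log s_j^2)^{-1/2}$, where $K_j$ is $\mathcal F_{j-1}$-measurable and $K_j\to0$ a.s. Then $\limsup_j\sum_{i\le j}Y_i\big/\sqrt{2s_j^2\log\log s_j^2}=1$ a.s.*

We also need two elementary estimates. Let $\mathcal G$ be generated by the partition of $[0,1]$ into $D$ equal intervals, and let $f$ be a trigonometric polynomial. If all frequencies of $f$ have modulus at most $K$, then Poincaré's inequality gives
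$$\|f-\mathbb E(f\mid\mathcal G)\|_2\ll(K/D)\|f\|_2.\tag{12}$$
If all have modulus at least $K$, then
$$\|\mathbb E(f\mid\mathcal G)\|_2\ll(D/K)^{1/2}\|f\|_2.\tag{13}$$
To see this, note that a $\mathcal G$-measurable $\psi$, extended periodically, satisfies $\|\psi(\cdot+t)-\psi\|_2^2\le4D|t|\,\|\psi\|_2^2$. Averaging over $0\le t\le1/K$ gives $\sum_{|n|\ge K}|\hat\psi(n)|^2\ll(D/K)\|\psi\|_2^2$, and (13) follows by duality.

**Blocks.** Assume $\delta\le1$ and put $\theta=\delta/4$. Take $N_1$ large and define
$$\ell_j=\log N_j,\qquad N_{j+1}=N_j+\lfloor N_j\ell_j^{-\theta}\rfloor.$$
Then $\ell_j\asymp j^{1/(1+\theta)}$. Write $e_j$ for any quantity that is $O_A(\ell_j^{-A})$ for every $A$. Such quantities are summable in $j$.

The last $\lfloor N_j\ell_j^{-2\theta}\rfloor$ integers of $(N_j,N_{j+1}]$ form the $j$-th *short block*. The others form the $j$-th *long block*. Let $(I_j)$ be either the sequence of long blocks or the sequence of short blocks. Put
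$$b_j=|I_j|,\qquad\Delta_j=\sum_{k\in I_j}\cos(2\pi n_kx).$$
Since $b_j=N_j^{1-o(1)}$, (10) gives $\|\Delta_j\|_p\ll_p\sqrt{b_j}$ for every $p<\infty$.

Let $f_j^-$ and $f_j^+$ be the least and greatest $n_k$ with $k\in I_j$. The hypothesis on $g'$ gives $f_{j+1}^-/f_j^+\ge\exp(c\,\ell_j^{2\theta})$ for some $c>0$. Choose a power of two $D_j$ within a factor $2$ of $(f_j^+f_{j+1}^-)^{1/2}$. Let $\mathcal F_j$ be generated by the dyadic intervals of length $1/D_j$.

For $j\ge2$, put $t_j=\sqrt{b_j}\,\ell_j^{\theta/4}$ and $\Delta_j^*=\Delta_j\mathbf 1_{\{|\Delta_j|\le t_j\}}$, and define the martingale differences
$$Y_j=\mathbb E(\Delta_j^*\mid\mathcal F_j)-\mathbb E(\Delta_j^*\mid\mathcal F_{j-1}).$$
The moment bounds give $\|\Delta_j-\Delta_j^*\|_2\le e_j\sqrt{b_j}$. With (12) and (13), this yields
$$|Y_j|\le2t_j,\qquad\|Y_j-\Delta_j\|_2\le e_j\sqrt{b_j}.\tag{14}$$

**Conditional variances.** Split $\Delta_j^2-b_j/2$ at the frequency $K=(D_{j-1}f_j^-)^{1/2}$. The high-frequency part has $L^2$ norm $O(b_j)$. By (13), its conditional expectation given $\mathcal F_{j-1}$ has norm at most $e_jb_j$.

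The low-frequency part has squared norm $\frac14\sum_{0<|\nu|<K}r(\nu)^2$, where $r(\nu)$ counts the pairs $k,l\in I_j$ with $n_k-n_l=\nu$. By (1), a pair with $|n_k-n_l|<K$ has $|k-l|\le N_{j+1}K/f_j^-\le e_jb_j$. A paired solution of $n_k-n_l=n_{k'}-n_{l'}\ne0$ has $(k,l)=(k',l')$. So Theorem 4 gives
$$\sum_{0<|\nu|<K}r(\nu)^2\le\sum_{0<|\nu|<K}r(\nu)+O(N_j^{7/4})\le e_jb_j^2.$$
Combining these bounds with (14), we obtain
$$\|\mathbb E(Y_j^2\mid\mathcal F_{j-1})-b_j/2\|_1\le e_jb_j.\tag{15}$$

**Conclusion.** Since $e_j$ is summable, (14) and (15) imply that, almost surely,
$$s_j^2\sim\tfrac12\sum_{i\le j}b_i,\qquad\sum_{2\le i\le j}|Y_i-\Delta_i|=O(\sqrt{N_j}).$$
There are $\gg\ell_j^\theta$ indices $i\le j$ with $b_i\asymp b_j$. Hence $t_j\ll s_j\ell_j^{-\theta/4}$ almost surely, and Stout's theorem applies to both $Y_j$ and $-Y_j$.

For the long blocks $s_j^2\sim N_j/2$, and for the short blocks $s_j^2=o(N_j)$. Adding the two contributions gives
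$$\limsup_j\frac{S_{N_j}}{\sqrt{N_j\log\log N_j}}=1\quad\text{a.e.}$$

Finally, (10) and (11) with large even $p$ show that
$$\mathbb P\Bigl(\max_{N_j\le n\le N_{j+1}}|S_n-S_{N_j}|>\sqrt{N_j}\Bigr)\le e_j.$$
The Borel–Cantelli lemma completes the proof. ∎

## 7. Examples and the proof of Corollary 3

Condition (A1) implies $g(x)/\log x\to\infty$. So $\lfloor e^{g(k)}\rfloor$ automatically satisfies (A2).

For $g(x)=x^\alpha$, we have $g^{(j)}/(g')^j=O(x^{-\alpha(j-1)})$ and $xg'(x)=\alpha x^\alpha$. Thus Theorem 2 implies Theorem 1.

*Proof of Corollary 3.* We may assume that the Hardy field contains $x$ and $\log x$. Each of its elements has a limit in $[-\infty,\infty]$.

Suppose that $g/\log x\to\infty$. L'Hôpital's rule gives first $xg'\to\infty$, and then $L'\to0$. Put $w_j=L^jg^{(j)}$. Then $w_2=-L'\to0$, and
$$w_{j+1}=w_j'/g'-jL'w_j.$$
If $w_j\to0$, then L'Hôpital's rule gives $\lim w_j'/g'=\lim w_j/g=0$, so $w_{j+1}\to0$. This proves (A1), and Theorem 2(a) applies.

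Otherwise $n_k=O(k^C)$ for some $C>0$. Then $S_N\ge N/2$ on an interval of length $\gg N^{-C}$ starting at $0$. For even $m>2C$, the $m$-th moment of $S_N/\sqrt N$ tends to infinity. ∎

For the partition numbers, put $z=\frac\pi6\sqrt{24k-1}$. The Hardy–Ramanujan–Rademacher formula gives
$$p(k)=\frac{\sqrt{12}}{24k-1}\Bigl(1-\frac1z\Bigr)e^{z}+O(e^{z/2}).$$
The logarithm of the main term is a logarithmico-exponential function of order $\sqrt k$. Hence $(p(k))$ is admissible, and all three parts of Theorem 2 hold for it.

Corollary 3 concerns moments only. It does not decide whether the CLT holds for sequences of polynomial growth such as $\lfloor k^c\rfloor$.
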